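# Post-Incompressible Dynamics at Order 2.5

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a compactly supported vortex in a three-dimensional inviscid isentropic gas. For small Mach number $\varepsilon$ it moves, to leading order, by the incompressible Euler equations. It also emits sound, and we determine how this emission acts back on the vortex. For prepared data we prove that, after an arbitrarily short time and for as long as the incompressible flow is smooth, the vorticity obeys a closed evolution equation up to an error $O(\varepsilon^6)$. The corrections of order $\varepsilon^2$ and $\varepsilon^4$ are conservative. The correction of order $\varepsilon^5$ removes energy at exactly the rate of Lighthill's eighth power law. We also find the pressure in the wave zone. For ill-prepared data it contains, besides Lighthill's quadrupole, a nonlinear term of the same size.

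## 1 Introduction

A subsonic jet turns only a minute fraction of its kinetic energy into noise. Lighthill [1] explained why. Since mass and momentum are conserved, an eddy radiates as a quadrupole. For an eddy of size $\ell$ and speed $\bar u$, in a gas with density $\rho_\infty$ and sound speed $c$, the radiated power is of order $\rho_\infty\bar u^8\ell^2/c^5$. This eighth power law is the starting point of aeroacoustics, and for colliding vortex rings the emitted wave form has been measured [2].

The energy has to come from the flow. Even without viscosity, the incompressible equations should therefore acquire a dissipative correction of relative order $\varepsilon^5$, where $\varepsilon=\bar u/c$. A binary star is damped by gravitational radiation at the same order [3], and as in that subject we count orders in powers of $\varepsilon^2$. On a formal level the sound field has been obtained by matched expansions [4] and expressed through the vorticity [5]. The back reaction has been computed formally for special vortices [6, 7] and for rotating shallow water [8].

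Mathematically, the task is to show that true solutions of the compressible equations behave in this way. Klainerman and Majda [9] justified the incompressible limit and its first acoustic correction, and Ukai [10] treated ill-prepared data in the whole space; see [11] for a survey. Cheng [12] proved an $O(\varepsilon^2)$ bound for the incompressible approximation. Layton and Novotný [13] studied Lighthill's wave equation as a low Mach number limit of viscous flow. These results stop well short of order $\varepsilon^5$, and we know of no rigorous derivation of the radiation reaction on a vortex. We give one here.

The system under consideration is
$$\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad \partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla p=0,\qquad p=\frac{\rho^\gamma-1}{\gamma\varepsilon^2},\tag{1.1}$$
on $\mathbb R^3$, with $\gamma>1$. The vorticity $\omega=\operatorname{curl}u$ satisfies
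$$\partial_t\omega=\operatorname{curl}(u\wedge\omega).\tag{1.2}$$
In the incompressible limit $u$ is the Biot–Savart field $B[\omega]=\operatorname{curl}(-\Delta)^{-1}\omega$. We show that, up to $O(\varepsilon^6)$, it is still determined by the instantaneous vorticity. The effective equation is
$$\partial_tw=\operatorname{curl}(V_\varepsilon[w]\wedge w),\qquad V_\varepsilon=B+\varepsilon^2V_2+\varepsilon^4V_4+\varepsilon^5V_5,\tag{1.3}$$
with explicit functionals $V_j$. The last one is
$$V_5(x)=\frac1{30\pi}\,Q^{(4)}x+\text{const},\qquad Q=\int B\otimes B\,dx,\tag{1.4}$$
where $Q^{(4)}$ is the fourth time derivative of $Q$ along the incompressible flow. Thus the radiation reaction is a uniform strain, the acoustic analogue of the Burke–Thorne potential [3].

We follow the strategy which Kunze and Spohn [14] developed for charges coupled to the Maxwell field. They prove that higher time derivatives of the true solution become slow once the initial transient has left. They then expand the retarded self-interaction in the delay, and remove the resulting higher time derivatives by means of the lower order dynamics.

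Their derivative bounds rely on a linear field equation, rigid sources and small charges, none of which is available for (1.1). We obtain such bounds from the dilation field $t\partial_t+x\cdot\nabla$. This field was used for the compressible Euler equations by Sideris [15], and its use inside the light cone goes back to Klainerman and Sideris [16]. We need no smallness of the flow. We also need no center manifold, because the time derivatives are eliminated along the true solution.

## 2 Scales

In (1.1) the vortex has size and speed of order one, and sound travels at speed $1/\varepsilon$. With $\kappa=(\gamma-1)/2$ we put
$$\sigma=\frac{\rho-1}{\varepsilon^2},\qquad q=\frac{\rho^\kappa-1}{\kappa\varepsilon},\qquad W=(q,u).$$
Then (1.1) takes the symmetric form
$$\partial_tW+\varepsilon^{-1}AW=N(W,W),\tag{2.1}$$
where $A(f,g)=(\operatorname{div}g,\nabla f)$ and
$$N\big((f,g),(f',g')\big)=-\big(g\cdot\nabla f'+\kappa f\operatorname{div}g',\ g\cdot\nabla g'+\kappa f\nabla f'\big).$$
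Let $P^\perp=\nabla\Delta^{-1}\operatorname{div}$ and $P=1-P^\perp$. We split $u=B+v$, with $B=Pu=B[\omega]$ and $v=P^\perp u$. We call $a=(q,v)$ the acoustic part of $W$.

Fix $\omega_0,q_0,d_0\in C_0^\infty(\mathbb R^3)$, where $\omega_0$ is a divergence free vector field. The initial data are
$$q(0)=\mu q_0,\qquad u(0)=B[\omega_0]+\mu\nabla\Delta^{-1}d_0 .\tag{2.2}$$
They are *prepared* if $\mu=\varepsilon$ and *ill-prepared* if $\mu=1$. For example, constant density together with $u(0)=B[\omega_0]$ is prepared.

Let $U$ be the incompressible Euler flow with $U(0)=B[\omega_0]$. We fix any $T$ such that $U\in C([0,T];H^s)$ for all $s$. Since $T$ can be increased slightly, it will suffice to prove estimates on compact subintervals of $]0,T[$. Constants may depend on these fixed quantities and on orders of differentiation, but never on $\varepsilon$.

The sound emitted by the vortex varies on the scale $y=\varepsilon x$. The data also launch a sharp pulse, located at $|y|=t$. We work behind this pulse, in the regions
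$$\Lambda_0=\{(t,y):|y|<t<T\},\qquad \Lambda=\Lambda_0\cap\{y\ne0\}.$$
The operator
$$S=t\partial_t+x\cdot\nabla_x=t\partial_t+y\cdot\nabla_y$$
has the same form on both scales. It satisfies $\partial S=(S+1)\partial$ for each first order derivative $\partial$, and it commutes with $P$.

We write $F=O_p(\varepsilon^b)$ on $\Lambda_0$ if, for each compact $K\subset\Lambda_0$ and all $j,\alpha$,
$$\sup_t\|\partial_t^j\partial_x^\alpha F(t)\|_{L^p(\{x:\,(t,\varepsilon x)\in K\})}\le C\varepsilon^b .$$
The same notation is used on $\Lambda$. By Sobolev embedding, $O_1(\varepsilon^b)\subset O_2(\varepsilon^b)\subset O_\infty(\varepsilon^b)$. Moreover $O_\infty(\varepsilon^b)\subset O_2(\varepsilon^{b-3/2})$.

## 3 Main results

We begin with two a priori estimates. Unless stated otherwise, they hold for both kinds of data.

**Lemma 3.1.** *For small $\varepsilon$ the solution of (2.1), (2.2) is smooth on $[0,T]$. On this interval, for all $k$ and $s$:*

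*(a) $\|S^kW\|_{H^s}\le C$;*

*(b) $\|B-U\|_{L^2}+\|a-e^{-tA/\varepsilon}a(0)\|_{L^2}\le C\varepsilon^{1/4}$;*

*(c) $\|S^ka\|_{H^s}\le C\varepsilon$ if the data are prepared.*

The proof is in Appendix A. Let $\omega_0,q_0,d_0$ be supported in $|x|\le R_1$, and set
$$R=R_1+1+T\sup_{\varepsilon,t}\big(1+\|u\|_\infty+\|U\|_\infty\big).$$
Denote by $\mathcal C$ the Fréchet space of smooth divergence free fields supported in $|x|\le R$. Denote by $Y_b$ the Fréchet space of smooth functions all of whose derivatives are $O(\langle x\rangle^{-b})$. Elements of $\mathcal C$ have mean zero, so $B:\mathcal C\to Y_3$ is continuous.

By (1.2) we have $\omega(t)\in\mathcal C$. Since $S^kB=B[(S+1)^k\omega]$ and $t\partial_t=S-x\cdot\nabla$, Lemma 3.1(a) gives
$$|S^kB|\le C\langle x\rangle^{-3}\ \text{ on }[0,T],\qquad \partial_t^jS^k\omega\ \text{ is bounded in }\mathcal C\text{ for }t\ge\delta>0.\tag{3.1}$$
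The next lemma, proved in Appendix B, says that the whole solution is slow behind the pulse.

**Lemma 3.2.** *(a) $W=O_2(1)$ on $\Lambda_0$. (b) $\nabla^nW=O_2(\varepsilon^n)$ on $\Lambda$, for every $n$.*

We now define the effective dynamics. For a symmetric tensor field $F$ let
$$K_jF(x)=\frac1{4\pi\,j!}\int\partial_{x_k}\partial_{x_l}|x-z|^{j-1}\,F_{kl}(z)\,dz ,$$
with distributional derivatives and summation over $k,l$. Thus $K_0F=-\Delta^{-1}\partial_k\partial_lF_{kl}$ and $K_1=0$. Furthermore
$$\Delta K_2=K_0,\qquad\Delta K_4=K_2,\qquad P^\perp\operatorname{div}F=-\nabla K_0F,\tag{3.2}$$
$$K_3F=\frac1{12\pi}\int\operatorname{tr}F\,dz,\qquad \nabla K_5F=\frac1{60\pi}\int\big((x-z)\operatorname{tr}F+2F(x-z)\big)\,dz,\tag{3.3}$$
where in the last integral the matrix $F=F(z)$ acts on the vector $x-z$.

The kernels of $K_0$, $P^\perp$, $\nabla K_2$, $K_2$, $\nabla K_4$ are homogeneous of degree $-\nu$, with $\nu=3,3,2,1,0$ respectively. These operators map $Y_b$ into $Y_\nu$ for $b>3$, because $\int\langle x-z\rangle^{-\nu}\langle z\rangle^{-b}dz\le C\langle x\rangle^{-\nu}$.

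A *polynomial functional* is a finite sum of continuous multilinear maps on $\mathcal C$, evaluated on the diagonal. For such an $F$ let
$$D_jF[\omega]=dF[\omega]\big(\operatorname{curl}(V_j[\omega]\wedge\omega)\big),\qquad V_0=B .$$
This is again a polynomial functional, with values in the same space. In particular $D_0$ is the time derivative along the incompressible flow. We define successively
$$\begin{aligned}
\Theta_0&=B\otimes B\in Y_6,\qquad\qquad p_0=K_0\Theta_0\in Y_3,\\
V_2&=-\nabla K_2D_0\Theta_0-P^\perp(p_0B)\in Y_2,\\
\Theta_2&=p_0B\otimes B+B\otimes V_2+V_2\otimes B+\kappa p_0^2I\in Y_5,\\
\sigma_2&=K_0\Theta_2+K_2D_0^2\Theta_0\in Y_1,\\
V_4&=-\nabla K_2(D_2\Theta_0+D_0\Theta_2)-\nabla K_4D_0^3\Theta_0-P^\perp(p_0V_2+\sigma_2B)\in Y_0,\\
V_5&=\nabla K_5D_0^4\Theta_0 .
\end{aligned}\tag{3.4}$$
Let $Q=\int\Theta_0\,dx$. Conservation of energy for the incompressible flow means $D_0\operatorname{tr}Q=0$. Hence (3.3) gives (1.4), with $Q^{(4)}=D_0^4Q$ trace free.

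The energy of the vortex is $\mathcal H_\varepsilon=H_0+\varepsilon^2H_2+\varepsilon^4H_4+\varepsilon^5H_5$, where
$$\begin{aligned}
H_0&=\tfrac12\int|B|^2,\qquad\qquad H_2=\tfrac12\int\big(p_0|B|^2+p_0^2\big),\\
H_4&=\int\Big(\tfrac12|V_2|^2+p_0B\cdot V_2+\tfrac12\sigma_2|B|^2+p_0\sigma_2+\tfrac{\gamma-2}6p_0^3\Big),\\
H_5&=\tfrac1{30\pi}\big(Q:D_0^3Q-D_0Q:D_0^2Q\big).
\end{aligned}$$
Here $H_0,H_2,H_4$ come from expanding the energy of the gas, and $H_5$ is the analogue of the Schott energy of electrodynamics.

Let $\mathcal C^s$ be the space of divergence free $H^s$ fields supported in $|x|\le R$. Put $Q_U(t)=\int U\otimes U\,dx$.

**Theorem 3.3.** *Assume that the data are prepared. Fix $t_0\in\,]0,T[$ and an integer $s\ge7$. For sufficiently small $\varepsilon$ the following holds on $[t_0,T]$.*

*(a) The velocity satisfies*
$$\|u(t)-V_\varepsilon[\omega(t)]\|_{H^{s+1}(|x|\le R)}\le C\varepsilon^6 .$$

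*(b) Equation (1.3) with $w(t_0)=\omega(t_0)$ has a unique solution $w\in L^\infty([t_0,T];\mathcal C^s)$, and*
$$\|\omega(t)-w(t)\|_{H^s}\le C\varepsilon^6 .$$

*(c) Along the true solution,*
$$\frac d{dt}\mathcal H_\varepsilon[\omega(t)]=-\frac{\varepsilon^5}{30\pi}\,|\ddot Q_U(t)|^2+O(\varepsilon^6).\tag{3.5}$$

To describe the sound field we need the radiation field of the initial pulse. By the classical asymptotics for free waves of finite energy [17], there is $\Phi\in L^2(\mathbb R\times S^2)$ such that, with $n=x/|x|$,
$$\Big\|e^{-\tau A}(q_0,\nabla\Delta^{-1}d_0)-\frac{\Phi(|x|-\tau,n)}{|x|}\,(1,n)\Big\|_{L^2}\to0\quad\text{as }\tau\to\infty .\tag{3.6}$$
For ill-prepared data let $e(n)=\int\Phi(r,n)^2dr$, the energy of the pulse per solid angle. For prepared data let $e=0$.

**Theorem 3.4.** *As $\varepsilon\to0$,*
$$\varepsilon^{-3}p(t,y/\varepsilon)\ \longrightarrow\ \partial_{y_k}\partial_{y_l}\frac{(Q_U)_{kl}(t-|y|)}{4\pi|y|}+\frac{\gamma+1}{4\pi}\int_{S^2}\frac{e(n)\,dn}{(t-n\cdot y)^3},\tag{3.7}$$
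*locally uniformly in $\Lambda$, together with all derivatives.*

**Remarks 3.5.** (a) In physical units the loss rate in (3.5) is $\rho_\infty|\ddot Q_U|^2/(30\pi c^5)$, which is the eighth power law with its exact constant. It agrees with the flux of the $1/|y|$ part of the quadrupole in (3.7), since $\int_{S^2}(n\cdot\ddot Q_Un/4\pi)^2dn=|\ddot Q_U|^2/30\pi$.

(b) The functionals $B,V_2,V_4,V_5$ are homogeneous in $\omega$, of degrees $1,3,5,6$. Hence only $V_5$ breaks the time reversal symmetry $w(t)\mapsto-w(-t)$ of (1.3). By Lemma 5.3, the strain $D_0^4Q$ and the loss rate $|D_0^2Q|^2$ are nonzero on an open dense subset of $\mathcal C$.

(c) For ill-prepared data with $(q_0,d_0)\ne0$, the last term in (3.7) is strictly positive. Lighthill's formula then fails at leading order, although the pulse has already passed. The extra term has the form of Westervelt's parametric radiation [18].

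(d) The waiting time $t_0>0$ is needed, since Theorem 3.3(a) fails at $t=0$ if $d_0\ne0$. The error in Theorem 3.3(b) is smaller than the radiation reaction term. We make no claim about times of order $\varepsilon^{-5}$, on which the losses would accumulate to order one.

## 4 Expansion of the velocity field

With $m=\rho u$ and Lighthill's tensor $\Theta=\rho u\otimes u+(p-\sigma)I$, equations (1.1) read
$$\varepsilon^2\partial_t\sigma+\operatorname{div}m=0,\qquad\partial_tm+\nabla\sigma=-\operatorname{div}\Theta .$$
We will use
$$v=P^\perp m-\varepsilon^2P^\perp(\sigma u),\qquad p-\sigma=\kappa\varepsilon^2\sigma^2+\varepsilon^4\sigma^3g(\varepsilon^2\sigma),\tag{4.1}$$
where $g$ is smooth. In particular $\Theta$ is quadratic in $W$, with coefficients that are smooth functions of $\varepsilon q$. Lemmas 3.1(a) and 3.2(a) therefore yield
$$\|S^k\Theta(t)\|_{L^1}\le C,\qquad\Theta=O_1(1)\ \text{ on }\Lambda_0 .\tag{4.2}$$

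### 4.1 The retarded representation

Put
$$\Sigma(t,y)=\varepsilon^{-3}\sigma(t,y/\varepsilon),\quad M(t,y)=\varepsilon^{-4}(P^\perp m)(t,y/\varepsilon),\quad\mathcal T(t,y)=\varepsilon^{-3}\Theta(t,y/\varepsilon).$$
Then $\partial_t\Sigma+\operatorname{div}M=0$ and $\partial_tM+\nabla\Sigma=-P^\perp\operatorname{div}\mathcal T$. For $t>0$ the operators $|D|^{-1}\sin t|D|$ and $-\Delta^{-1}\cos t|D|$ have the kernels
$$E=\frac{\delta(t-|y|)}{4\pi|y|},\qquad E_1=\frac{\mathbf 1_{\{0<t<|y|\}}}{4\pi|y|}.$$
Both vanish for $|y|<t$. The data $\Sigma(0)$ and $\operatorname{div}M(0)$ are supported in $|y|\le\varepsilon R$, so they do not contribute for $|y|<t-\varepsilon R$. In that region Duhamel's formula gives
$$\Sigma=\partial_k\partial_lE*\mathcal T_{kl},\qquad M=\nabla\partial_k\partial_lE_1*\mathcal T_{kl},\tag{4.3}$$
where sources are extended by zero to $t<0$.

**Lemma 4.1.** *Let $\mathcal O\subset\Lambda_0$ be open, and let $L$ be $\Delta$ or $\Delta-\partial_t^2$. Suppose that for some $r$ and all $k$ the family $S^kF^\varepsilon$ is bounded in $H^{-r}_{\rm loc}(\mathcal O)$, and that $LF^\varepsilon$ is bounded in $C^\infty(\mathcal O)$. Then $F^\varepsilon$ is bounded in $C^\infty(\mathcal O)$.*

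**Proof.** If $|y|<t$, the forms $|\xi|^2$ and $|\xi|^2-\tau^2$ are positive definite on the hyperplane $t\tau+y\cdot\xi=0$. Hence near any point of $\mathcal O$ the operator $L+\lambda S^2$ is elliptic for large $\lambda$. Since
$$(L+\lambda S^2)S^kF^\varepsilon=(S+2)^kLF^\varepsilon+\lambda S^{k+2}F^\varepsilon,$$
the interior elliptic estimate gains two derivatives for all $k$ simultaneously. The claim follows by iteration. $\square$

**Lemma 4.2.** *Let $\sup_t\|S^kF^\varepsilon(t)\|_{L^1}\le C_k$ for all $k$, and let $\mathcal O\subset\Lambda_0$ be open. If $F^\varepsilon$ is bounded in $C^\infty(\mathcal O)$, then so are $\partial_k\partial_lE*F^\varepsilon_{kl}$ and $\nabla\partial_k\partial_lE_1*F^\varepsilon_{kl}$. For vector fields the same is true of $P^\perp F^\varepsilon$.*

**Proof.** By homogeneity, $S(E*F)=E*(S+2)F$ and $S(E_1*F)=E_1*(S+3)F$. Convolution with $E$ or $E_1$, and also $\Delta^{-1}$, maps $L^\infty_tL^1_y$ boundedly into $L^1_{\rm loc}$. Thus all $S$-derivatives of the three expressions are bounded in $H^{-6}_{\rm loc}$. Now apply Lemma 4.1 three times, using in turn $(\partial_t^2-\Delta)E=\delta$, $\Delta E_1=-\partial_tE$, and $\Delta P^\perp=\nabla\operatorname{div}$. $\square$

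For the rest of this section the data are prepared, and all estimates refer to $\Lambda_0$.

Fix a compact $K\subset\Lambda_0$, and $\eta>0$ such that $t-|y|>4\eta$ and $t<T-2\eta$ on $K$. Choose $\chi\in C_0^\infty(\Lambda_0)$ equal to one near $K$ and on $[2\eta,T-\eta]\times\{|y|\le\eta\}$. Choose a smooth $\zeta(y)$ equal to one for $|y|\le\eta/2$ and to zero for $|y|\ge\eta$. We split
$$\mathcal T=\chi\mathcal T+(1-\chi)\zeta\mathcal T+(1-\chi)(1-\zeta)\mathcal T .$$

The second piece is supported where $|y|\le\eta$ and either $t\le2\eta$ or $t\ge T-\eta$. By the support properties of $E$ and $E_1$, it does not contribute to (4.3) near $K$.

For the third piece, Lemma 3.1(c) and (3.1) give
$$\|S^kW\|_{L^2(|x|\ge\eta/2\varepsilon)}\le C\varepsilon .\tag{4.4}$$
So all its $S$-derivatives are $O(\varepsilon^2)$ in $L^1$. It vanishes near $K$, and by Lemma 4.2 it contributes $O(\varepsilon^2)$ to $\Sigma$ and $M$ there, with all derivatives.

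Write $F^\chi=\chi(t,\varepsilon x)F$ and $r=|x-z|$. We have shown that, for $(t,\varepsilon x)\in K$,
$$\begin{aligned}
\sigma&=\partial_k\partial_l\int\frac{\Theta^\chi_{kl}(t-\varepsilon r,z)}{4\pi r}\,dz+O_\infty(\varepsilon^5),\\
P^\perp m&=\nabla\partial_k\partial_l\int\frac1{4\pi r}\int_{t-\varepsilon r}^t\Theta^\chi_{kl}(t',z)\,dt'\,dz+O_\infty(\varepsilon^6).
\end{aligned}\tag{4.5}$$

The term $P^\perp(\sigma u)$ is localized in the same way. Lemma 3.1(c) gives $\|S^k\sigma\|_{L^2}\le C$. By (4.4), all $S$-derivatives of $(1-\chi)(1-\zeta)(\sigma u)(t,y/\varepsilon)$ are therefore $O(\varepsilon^4)$ in $L^1(dy)$. Since $(1-\chi)\zeta=0$ at the times occurring in $K$, Lemma 4.2 gives
$$P^\perp(\sigma u)=P^\perp(\sigma u)^\chi+O_\infty(\varepsilon^4).\tag{4.6}$$

### 4.2 Expansion in the delay

We apply Taylor's formula in $\varepsilon r$ to (4.5). For $n\ge2$ this gives
$$\sigma=\sum_{j<n}(-\varepsilon)^jK_j\partial_t^j\Theta^\chi+\varepsilon^n\mathcal R_{n-3}+O_\infty(\varepsilon^5),\tag{4.7}$$
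$$P^\perp m=-\sum_{1\le j<n}(-\varepsilon)^j\nabla K_j\partial_t^{j-1}\Theta^\chi+\varepsilon^n\mathcal R_{n-4}+O_\infty(\varepsilon^6).\tag{4.8}$$
Here $\mathcal R_\nu$ denotes a function each of whose derivatives is bounded by
$$C\int|x-z|^\nu\,\Theta^*(z)\,dz,$$
where $\Theta^*(z)$ is the supremum over $t$ of the moduli of finitely many derivatives of $\Theta^\chi(t,z)$.

To verify this bound, note that the Taylor remainder under the $z$-integral is $\varepsilon^nr^{n-1}$ times an average over $\lambda\in[0,1]$ of a time derivative of $\Theta^\chi(t-\lambda\varepsilon r,z)$. We let the two or three explicit $x$-derivatives in (4.5) act on $r$. Each costs a factor $C/r$, because $\varepsilon r\le2T$. The resulting singularity is at worst $r^{-2}$, which is integrable. Any further derivatives are placed on $\Theta^\chi$ by translation invariance.

For functions with compact support in time we have $\sup_t|F|\le\int|\partial_tF|\,dt$. Hence (4.2) shows that $\Theta^*$ is bounded in $L^1\cap L^\infty$. Consequently
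$$\mathcal R_{-2}=O_2(1),\qquad\mathcal R_{-1},\ \mathcal R_0=O_\infty(1).\tag{4.9}$$

### 4.3 Elimination of the time derivatives

Let $O_R(\varepsilon^b)$ denote a bound with all derivatives for $|x|\le R$, on compact subintervals of $]0,T[$. Functionals are now evaluated at $\omega(t)$. We use three rules.

*(i) Errors.* Let the error be multiplied by $\chi$. Then $K_0$ and $P^\perp$ preserve $O_2(\varepsilon^b)$. The operator $\nabla K_2$ maps $O_2(\varepsilon^b)$ to $O_\infty(\varepsilon^b)$, since its kernel lies in $L^1+L^2$. The operators $K_2$, $K_3$, $\nabla K_4$ map $O_1(\varepsilon^b)$ to $O_\infty(\varepsilon^b)$. Finally, $\nabla K_5$ maps $O_1(\varepsilon^b)$ to $O_\infty(\varepsilon^{b-1})$, since $r\le2T/\varepsilon$.

*(ii) Cutoffs.* Let $F$ be a polynomial functional with values in $Y_b$, $b>3$. By (3.1) all its time derivatives are bounded in $Y_b$. For $(t,\varepsilon x)\in K$, the function $(F-F^\chi)(t,\cdot)$ is supported where $|z|$ and $|x-z|$ are at least a constant times $1/\varepsilon$. An operator with kernel of degree $-\nu$, where $b+\nu>3$, therefore maps it to $O_\infty(\varepsilon^{b+\nu-3})$. In each use below this is at most the stated error.

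*(iii) Time derivatives.* By (1.2), $\partial_tF=D_0F+dF[\omega](\operatorname{curl}(v\wedge\omega))$. If $v=O_R(\varepsilon^2)$, it follows inductively that
$$\partial_t^jF=D_0^jF+O(\varepsilon^2).$$
If $v=\varepsilon^2V_2+O_R(\varepsilon^4)$, then
$$\partial_tF=D_0F+\varepsilon^2D_2F+O(\varepsilon^4).$$
These estimates hold in $Y_b$, with all time derivatives.

The conclusion of each step below does not involve $\chi$ and holds for every $K$. It may therefore be used on the support of $\chi$ in the next step.

*Step 1.* Take $n=2$ in (4.7) and (4.8). By (4.9),
$$\sigma=K_0\Theta^\chi+O_\infty(\varepsilon^2)=O_2(1),\qquad P^\perp m=O_2(\varepsilon^2).$$
From (4.1) and (4.6) we get $v=O_2(\varepsilon^2)$. Inserting this in the definition of $\Theta$, and then in the formula for $\sigma$, we obtain
$$v=O_2(\varepsilon^2),\qquad\Theta=\Theta_0+O_1(\varepsilon^2),\qquad\sigma=p_0+O_\infty(\varepsilon^2).\tag{4.10}$$
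Thus $\Theta^*$ is at most $C\langle z\rangle^{-6}$ plus a function with $L^1$ norm $O(\varepsilon^2)$ supported in $|z|\le T/\varepsilon$. Hence
$$\mathcal R_1=\langle x\rangle O_\infty(1),\qquad\mathcal R_2=O_R(1).\tag{4.11}$$

*Step 2.* Take $n=4$ in (4.8), and note that $\nabla K_3=0$. By (4.10) and the three rules,
$$P^\perp m=-\varepsilon^2\nabla K_2D_0\Theta_0+O_\infty(\varepsilon^4).$$
Also $\sigma u=p_0B+(\sigma-p_0)B+\sigma v=p_0B+O_2(\varepsilon^2)$. So (4.1) and (4.6) give
$$\tilde v:=v-\varepsilon^2V_2=O_\infty(\varepsilon^4).\tag{4.12}$$

*Step 3.* By (4.1),
$$\begin{aligned}\Theta-\Theta_0-\varepsilon^2\Theta_2={}&B\otimes\tilde v+\tilde v\otimes B+v\otimes v+\varepsilon^2(\sigma u\otimes u-p_0B\otimes B)\\&+\varepsilon^2\kappa(\sigma-p_0)(\sigma+p_0)I+\varepsilon^4\sigma^3g(\varepsilon^2\sigma)I .\end{aligned}$$
By (4.10) and (4.12), every term on the right is $O_2(\varepsilon^4)$. Therefore
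$$\Theta=\Theta_0+\varepsilon^2\Theta_2+O_2(\varepsilon^4).\tag{4.13}$$

Now take $n=4$ in (4.7). The term with $j=3$ is negligible, because
$$K_3\partial_t^3\Theta^\chi=\frac1{12\pi}D_0^3\operatorname{tr}Q+O_\infty(\varepsilon^2)=O_\infty(\varepsilon^2).$$
We use (4.13) for $j=0$, (4.10) for $j=2$, and (4.11) for the remainder. This gives
$$\sigma=p_0+\varepsilon^2\sigma_2+\langle x\rangle O_\infty(\varepsilon^4).$$
Since $\langle x\rangle B=O_2(1)$, it follows that
$$\sigma u-p_0B-\varepsilon^2(p_0V_2+\sigma_2B)=(\sigma-p_0-\varepsilon^2\sigma_2)B+(\sigma-p_0)v+p_0\tilde v=O_2(\varepsilon^4).\tag{4.14}$$

### 4.4 Summary of the expansion

Finally take $n=6$ in (4.8). By (4.11),
$$P^\perp m=-\varepsilon^2\nabla K_2\partial_t\Theta^\chi-\varepsilon^4\nabla K_4\partial_t^3\Theta^\chi+\varepsilon^5\nabla K_5\partial_t^4\Theta^\chi+O_R(\varepsilon^6).$$
Rules (i)–(iii), with (4.13) for the first term and (4.10) for the other two, yield
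$$\begin{aligned}
\nabla K_2\partial_t\Theta^\chi&=\nabla K_2\big(D_0\Theta_0+\varepsilon^2D_2\Theta_0+\varepsilon^2D_0\Theta_2\big)+O_R(\varepsilon^4),\\
\nabla K_4\partial_t^3\Theta^\chi&=\nabla K_4D_0^3\Theta_0+O_R(\varepsilon^2),\\
\nabla K_5\partial_t^4\Theta^\chi&=V_5+O_R(\varepsilon).
\end{aligned}$$
From (4.6) and (4.14) we have
$$P^\perp(\sigma u)=P^\perp\big(p_0B+\varepsilon^2(p_0V_2+\sigma_2B)\big)+O_R(\varepsilon^4).$$
Substituting into (4.1) and comparing with (3.4), we obtain the following lemma.

**Lemma 4.3.** *For prepared data, $u=V_\varepsilon[\omega]+O_R(\varepsilon^6)$.*

## 5 Construction of the effective dynamics

Each application of $D_j$ costs one derivative. We first check that the operators $K_j$ make up for this loss.

**Lemma 5.1.** *For $s\ge6$, the functionals $B,V_2,V_4,V_5$ are bounded polynomial maps from $\mathcal C^s$ to $H^{s+1}(|x|\le R)$. In particular they are Lipschitz on bounded sets.*

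**Proof.** The operators $K_0$ and $P^\perp$ preserve $H^r$. The symbol of $\nabla K_2$ is $O(|\xi|^{-1})$, so it maps $H^r\cap L^1$ to $H^{r+1}$. Likewise, for $r\ge2$ and $F\in H^r\cap L^1$, the functions $K_2F$ and $\nabla K_4F$ are bounded, and $\nabla K_2F$ and $\nabla^3K_4F$ lie in $H^{r+1}$.

For $\omega\in\mathcal C^s$ we have $B,p_0\in H^{s+1}$, and $D_0^k\Theta_0\in H^{s+1-k}\cap L^1$ for $k\le4$. Hence $V_2\in H^{s+1}$ and $\Theta_2\in H^{s+1}\cap L^1$. It follows that $D_2\Theta_0$ and $D_0\Theta_2$ lie in $H^s\cap L^1$. Moreover $\sigma_2$ is bounded and has its gradient in $H^s$, so that $\sigma_2B\in H^{s+1}$. Therefore each term of $V_4$ lies in $H^{s+1}(|x|\le R)$.

Finally, $V_5$ is affine in $x$. Its coefficients are controlled by $|D_0^4\Theta_0|\le C\langle x\rangle^{-6}$, which holds because $D_0^k\omega\in\mathcal C^2$ for $k\le4$. All these estimates are multilinear. $\square$

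**Lemma 5.2.** *On $\mathcal C$ we have $D_0H_0=0$ and*
$$D_0H_2+D_2H_0=0,\qquad D_0H_4+D_2H_2+D_4H_0=0,\qquad D_0H_5+D_5H_0=-\frac{|D_0^2Q|^2}{30\pi}.$$

**Proof.** Since $D_jB=P(V_j\wedge\omega)$, we have
$$D_jH_0=\int V_j\cdot(\omega\wedge B),$$
which vanishes for $j=0$. From $\omega\wedge B=\operatorname{div}\Theta_0-\frac12\nabla|B|^2$ we obtain, for every trace free matrix $J$ and every vector $c$,
$$\int(Jx+c)\cdot(B\wedge\omega)\,dx=J:Q .\tag{5.1}$$
Thus $D_5H_0=-Q:D_0^4Q/30\pi$. Since $30\pi D_0H_5=Q:D_0^4Q-|D_0^2Q|^2$, the last identity follows.

For the other two, put
$$m_2=V_2+p_0B,\qquad m_4=V_4+p_0V_2+\sigma_2B,$$
$$b_0=p_0+\tfrac12|B|^2,\qquad b_2=\sigma_2+B\cdot V_2+\tfrac{\gamma-2}2p_0^2 .$$
We claim that
$$D_0p_0+\operatorname{div}m_2=0,\qquad D_2p_0+D_0\sigma_2+\operatorname{div}m_4=0,\tag{5.2}$$
$$D_0B+\omega\wedge B+\nabla b_0=0,\qquad D_2B+D_0V_2+\omega\wedge V_2+\nabla b_2=0 .\tag{5.3}$$
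Equations (5.2) follow from (3.2) and (3.4). The first equation in (5.3) is the incompressible Euler equation.

Let $Z\in L^2$ denote the left side of the second equation in (5.3). Clearly $PZ=0$. The first equations in (5.2) and (5.3) give
$$D_0(p_0B)+\operatorname{div}\Theta_2=\omega\wedge V_2+\nabla\big(B\cdot V_2+\tfrac{\gamma-2}2p_0^2\big).$$
Hence $Z=D_2B+D_0m_2+\operatorname{div}\Theta_2+\nabla\sigma_2$, and therefore
$$P^\perp Z=-\nabla K_2D_0^2\Theta_0-\nabla K_0\Theta_2+\nabla\sigma_2=0 .$$
This proves the claim.

Next, $\int V_2\cdot D_jB=0$, since $V_2$ is a gradient in $L^2$. Also $\int V_4\cdot D_0B=0$. Indeed, $V_4$ is a bounded gradient, and $D_0B=P(B\wedge\omega)=O(|x|^{-4})$ because $B\wedge\omega$ has mean zero. Differentiating $H_2$ and $H_4$, we thus find
$$D_jH_2=\int(b_0D_jp_0+m_2\cdot D_jB),$$
$$D_0H_4=\int\big(m_2\cdot D_0V_2+m_4\cdot D_0B+b_2D_0p_0+b_0D_0\sigma_2\big).$$
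Inserting (5.2) and (5.3) gives
$$D_0H_2+D_2H_0=-\int\operatorname{div}(b_0m_2),$$
$$D_0H_4+D_2H_2+D_4H_0=-\int\operatorname{div}(b_2m_2+b_0m_4)-\int p_0\big(B\cdot(\omega\wedge V_2)+V_2\cdot(\omega\wedge B)\big).$$
The last integrand is zero. The divergences integrate to zero, since the fluxes are $O(|x|^{-3})$. $\square$

**Lemma 5.3.** *The functionals $D_0^4Q$ and $D_0^2Q$ are nonzero on an open dense subset of $\mathcal C$.*

**Proof.** Both are polynomials, so it suffices to show that $D_0^4Q\not\equiv0$. Suppose it vanishes on $\mathcal C$. By scaling, it then vanishes for all compactly supported vorticities.

In cylindrical coordinates $(r,\varphi,x_3)$, consider $\omega=f(r,x_3)e_\varphi$, where $f$ is smooth, odd in $x_3$, and compactly supported away from $r=0$ and $x_3=0$. The corresponding Euler flow is axisymmetric without swirl, and hence smooth for all $t\in\mathbb R$ [19]. Along this flow $Q$ is a polynomial in $t$ bounded by the energy, so it is constant.

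Consider Möhring's moment [5]
$$G=\int x_3(x\wedge\omega)_3\,dx=\int x_3rf\,dx .$$
Since $\operatorname{curl}(x_3\,e_3\wedge x)=3x_3e_3-x$, equation (5.1) gives $\dot G=3Q_{33}-\operatorname{tr}Q$. The condition $x_3f\ge0$ is preserved, because $f/r$ is transported and the plane $x_3=0$ is invariant. Under this condition $G$ is affine and nonnegative on $\mathbb R$, so $3Q_{33}=\operatorname{tr}Q$.

A quadratic form that vanishes on a convex cone vanishes on its span. Hence $3Q_{33}=\operatorname{tr}Q$ also holds without the sign condition. But take $B=\operatorname{curl}(\psi(r,x_3/\lambda)e_\varphi)$, with $\psi\ne0$ of the same type as $f$. Then $Q_{33}/\operatorname{tr}Q\to0$ as $\lambda\to0$, a contradiction. $\square$

## 6 Comparison of the true and the effective flow

We prove Theorem 3.3. Part (a) is Lemma 4.3.

For (b) we use the standard estimate for the linear transport equation $\partial_td=\operatorname{curl}(V\wedge d)+h$, with $d$ divergence free and supported in $|x|\le R$. For $r\ge3$,
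$$\frac d{dt}\|d\|_{H^r}\le C\|V\|_{H^{r+1}(|x|\le R)}\|d\|_{H^r}+\|h\|_{H^r}.\tag{6.1}$$
Let $\mathcal X$ be the set of all $w\in C([t_0,T];\mathcal C^{s-1})$ with
$$\|w(t)-\omega(t)\|_{H^s}\le\varepsilon^6e^{\lambda(t-t_0)} .$$
Here $\lambda$ will be chosen below, and $\varepsilon$ is so small that $\varepsilon^6e^{\lambda T}\le1$. For $w\in\mathcal X$, part (a) and Lemma 5.1 give
$$\|V_\varepsilon[w]-u\|_{H^{s+1}(|x|\le R)}\le C\varepsilon^6e^{\lambda(t-t_0)},\tag{6.2}$$
with $C$ independent of $\lambda$.

Let $\hat w$ solve $\partial_t\hat w=\operatorname{curl}(V_\varepsilon[w]\wedge\hat w)$ with $\hat w(t_0)=\omega(t_0)$. For small $\varepsilon$ we have $|V_\varepsilon[w]|\le|u|+1$ on the ball. By the choice of $R$, the support of $\hat w$ therefore stays in $|x|\le R-1$.

The difference $d=\hat w-\omega$ solves the transport equation with $V=V_\varepsilon[w]$ and $h=\operatorname{curl}((V_\varepsilon[w]-u)\wedge\omega)$. Since $\omega$ is bounded in $H^{s+1}$, (6.1) and (6.2) yield
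$$\|d(t)\|_{H^s}\le\frac C{\lambda-C}\,\varepsilon^6e^{\lambda(t-t_0)} .$$
So for a large fixed $\lambda$, the map $w\mapsto\hat w$ sends $\mathcal X$ into itself.

For two elements of $\mathcal X$, we apply (6.1) and Lemma 5.1 at the level $s-1$, and obtain
$$\frac d{dt}\|\hat w_1-\hat w_2\|_{H^{s-1}}\le C\|\hat w_1-\hat w_2\|_{H^{s-1}}+C\|w_1-w_2\|_{H^{s-1}} .$$
Thus the map is a contraction in an exponentially weighted norm of $C([t_0,T];\mathcal C^{s-1})$, in which $\mathcal X$ is closed. Its fixed point is the required solution. The same inequality gives uniqueness in $L^\infty([t_0,T];\mathcal C^s)$.

For (c), equation (1.2) and Lemmas 4.3 and 5.2 give
$$\frac d{dt}\mathcal H_\varepsilon[\omega]=(D_0+\varepsilon^2D_2+\varepsilon^4D_4+\varepsilon^5D_5)\mathcal H_\varepsilon+O(\varepsilon^6)=-\frac{\varepsilon^5}{30\pi}|D_0^2Q[\omega]|^2+O(\varepsilon^6).$$
Let $\Omega=\operatorname{curl}U$. The difference $d=\omega-\Omega$ vanishes at $t=0$ and satisfies
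$$\partial_td=\operatorname{curl}(u\wedge d)+\operatorname{curl}\big((B[d]+v)\wedge\Omega\big).$$
By Lemma 3.1(c) and (6.1), $d=O(\varepsilon)$ in every $H^r$. Hence $D_0^2Q[\omega]=\ddot Q_U+O(\varepsilon)$, which proves (3.5). $\square$

## 7 The wave zone

We prove Theorem 3.4. By Lemma 3.2(b), the function $\varepsilon^{-3/2}W(t,y/\varepsilon)$ is bounded in $C^\infty(\Lambda)$. Hence so is $\mathcal T$. By (4.2), (4.3) and Lemma 4.2, the family $\Sigma$ is bounded in $C^\infty(\Lambda)$ as well. Since $\rho=1+\varepsilon^5\Sigma$, we have $\varepsilon^{-3}p(t,y/\varepsilon)=\Sigma+O(\varepsilon^5)$ in $C^\infty(\Lambda)$. It remains to identify the limit of $\Sigma$ as a distribution.

We have $\Theta=u\otimes u+\kappa q^2I+O(\varepsilon)|W|^2$. Fix $t>0$. By Lemma 3.1(b) and (3.6), up to an error tending to zero in $L^2$, $W$ is the sum of $(0,U)$ and the outgoing pulse; the latter is negligible for prepared data. The pulse concentrates at $|x|=t/\varepsilon$, so its product with $U$ tends to zero in $L^1$. Thus, weakly as measures in $y$,
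$$\mathcal T(t)\ \rightharpoonup\ Q_U(t)\,\delta_0+\int_{S^2}e(n)\,(n\otimes n+\kappa I)\,\delta_{tn}\,dn .$$
By (4.2) the convergence also holds in space-time, and we may pass to the limit in (4.3).

The first term gives the quadrupole in (3.7). For the second term and $|y|<t$, the retarded potential of the moving point $\delta_{tn}$ is
$$\int_0^t\frac{\delta(t-t'-|y-t'n|)}{4\pi|y-t'n|}\,dt'=\frac1{4\pi(t-n\cdot y)} .$$
Applying $(n_kn_l+\kappa\delta_{kl})\partial_k\partial_l$ gives $2(1+\kappa)/\big(4\pi(t-n\cdot y)^3\big)$. Since $2(1+\kappa)=\gamma+1$, this proves (3.7). $\square$

## 8 Appendix A: Proof of Lemma 3.1

The operator $A$ is skew-adjoint, and $N(Z,\cdot)$ is a first order operator with symmetric coefficient matrices. Hence
$$\frac d{dt}\|W\|_{H^s}\le C_s\|\nabla W\|_\infty\|W\|_{H^s},$$
and the local smooth solution continues as long as $\int\|\nabla W\|_\infty dt$ is finite [20]. Let $P^\perp$ act as the identity on the scalar component. Then
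$$\partial_tB=-P(u\cdot\nabla u),\qquad\partial_ta+\varepsilon^{-1}Aa=P^\perp N(W,W).\tag{8.1}$$

*Existence.* We argue by dispersion, in the spirit of [10]. Suppose that
$$\int_0^{T'}\|\nabla W\|_\infty dt\le1+\int_0^T\|\nabla U\|_\infty dt\tag{8.2}$$
for some $T'\le T$. Then $W$ is bounded in every $H^s$ on $[0,T']$.

If the vector part of $a_0$ is a gradient, Strichartz's inequality [21] gives
$$\|e^{-tA/\varepsilon}a_0\|_{L^4(\mathbb R\times\mathbb R^3)}\le C\varepsilon^{1/4}\|a_0\|_{H^{1/2}} .$$
By Duhamel's formula and the embedding $W^{2,4}\subset W^{1,\infty}$,
$$\int_0^{T'}\|a\|_{W^{1,\infty}}dt\le C\varepsilon^{1/4}.\tag{8.3}$$
Since $u\cdot\nabla u=B\cdot\nabla B+u\cdot\nabla v+v\cdot\nabla B$, equation (8.1) gives
$$\frac d{dt}\|B-U\|_{L^2}\le C\|B-U\|_{L^2}+C\|a\|_{W^{1,\infty}} .$$
Therefore $\|B-U\|_{L^2}\le C\varepsilon^{1/4}$, and by interpolation $\|\nabla(B-U)\|_\infty\to0$. For small $\varepsilon$, (8.2) thus holds with $1/2$ in place of $1$. By continuity the solution exists on $[0,T]$. The density stays positive, because $\varepsilon q\to0$ uniformly.

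*Part (a).* Applying $(S+1)^k$ to (2.1), we get
$$(\partial_t+\varepsilon^{-1}A)S^kW=\sum_{j=0}^k\binom kjN(S^jW,S^{k-j}W).$$
The data $(x\cdot\nabla)^kW(0)$ are bounded in every $H^s$. Suppose that $S^jW$ is bounded in every $H^s$ for $j<k$. Then the displayed equation is a linear symmetric hyperbolic system for $S^kW$. Apart from the skew-adjoint term, its coefficients and source are bounded in every $H^s$. By local uniqueness, the smooth function $S^kW$ coincides with the $H^s$ solution of this system. The energy estimate then proves (a) by induction on $k$.

*Parts (b) and (c).* Put $\tilde a=a-(\varepsilon p_0,0)$, with $p_0=K_0(B\otimes B)$. We have
$$P^\perp N((0,B),(0,B))=(0,\nabla p_0)=\varepsilon^{-1}A(\varepsilon p_0,0).$$
Hence
$$\partial_t\tilde a+\varepsilon^{-1}A\tilde a=P^\perp\big[N(W,a)+N(a,(0,B))\big]-(\varepsilon\partial_tp_0,0).\tag{8.4}$$
By (a) and the first equation in (8.1), $S^kp_0$ and $S^k\partial_tp_0$ are bounded in every $H^s$. By (8.3), the right side of (8.4) is $O(\varepsilon^{1/4})$ in $L^1_tL^2_x$. This completes (b).

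For prepared data, $S^k\tilde a(0)=O(\varepsilon)$ in every $H^s$. We apply $(S+1)^k$ to (8.4) and use $P^\perp S^k\tilde a=S^k\tilde a$. The top order term $N(W,S^k\tilde a)$ is handled by integration by parts. This gives
$$\frac d{dt}\|S^k\tilde a\|_{H^s}\le C\Big(\|S^k\tilde a\|_{H^s}+\sum_{j<k}\|S^j\tilde a\|_{H^{s+1}}+\varepsilon\Big).$$
Induction on $k$ proves (c). $\square$

## 9 Appendix B: Proof of Lemma 3.2

Let $\chi\in C_0^\infty(\Lambda_0)$ and $\chi_\varepsilon=\chi(t,\varepsilon x)$. For $Z=(f,g)\in H^1$ we have
$$\|\nabla Z\|_{L^2}^2=\|AZ\|_{L^2}^2+\|\operatorname{curl}g\|_{L^2}^2 .$$
We apply this to $\chi_\varepsilon Z$, noting that $\nabla\chi_\varepsilon=O(\varepsilon)$. If $\operatorname{curl}g=0$ on the support of $\chi_\varepsilon$, we obtain
$$\|\chi_\varepsilon\nabla Z\|_{L^2}\le\|\chi_\varepsilon AZ\|_{L^2}+C\varepsilon\|Z\|_{L^2(\operatorname{supp}\chi_\varepsilon)} .\tag{9.1}$$
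On this support, $t$ is bounded below and $|x|\le\vartheta t/\varepsilon$ for some $\vartheta<1$. The term $x\cdot\nabla Z$ can therefore be absorbed, and (9.1) implies
$$\varepsilon^{-1}\|\chi_\varepsilon\nabla Z\|_{L^2}\le C\|\chi_\varepsilon(\varepsilon^{-1}tA-x\cdot\nabla)Z\|_{L^2}+C\|Z\|_{L^2(\operatorname{supp}\chi_\varepsilon)} .\tag{9.2}$$

*Part (a).* Call a function *locally bounded* if its $L^2$ norm on $\{x:(t,\varepsilon x)\in K\}$ is bounded uniformly in $t$ and $\varepsilon$, for each compact $K\subset\Lambda_0$. We prove by induction on $j$ that $\partial_t^i\partial_x^\alpha S^kW$ is locally bounded for $i\le j$ and all $\alpha,k$. The case $j=0$ is Lemma 3.1(a). By (3.1), the part $(0,B)$ of $W$ satisfies the assertion for every $j$.

Assume the assertion for $j$, and let $Z=\partial_t^j\partial_x^\alpha S^ka$. The vector part of $Z$ is curl free, and
$$\partial_tZ+\varepsilon^{-1}AZ=F,\qquad F=\partial_t^j\partial_x^\alpha(S+1)^k\big[N(W,W)-(0,\partial_tB)\big].$$
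By the induction hypothesis and Sobolev embedding, $F$, $Z$ and $SZ$ are locally bounded. Substituting $t\partial_t=S-x\cdot\nabla$ gives
$$(\varepsilon^{-1}tA-x\cdot\nabla)Z=tF-SZ .$$
By (9.2), $\varepsilon^{-1}\nabla Z$ is locally bounded. Hence so is $\partial_tZ=F-\varepsilon^{-1}AZ$, which is the assertion for $j+1$.

*Part (b).* Now let $\chi\in C_0^\infty(\Lambda)$. For small $\varepsilon$ the vorticity vanishes on the support of $\chi_\varepsilon$, so (9.1) applies to all derivatives of $W$ itself. Suppose that $\nabla^iW=O_2(\varepsilon^i)$ on $\Lambda$ for $i\le n$. For $n=0$ this is part (a).

Each term of $\nabla^nN(W,W)$ is a product of some $\nabla^iW=O_\infty(\varepsilon^i)$ with a first derivative of $\nabla^{n-i}W=O_2(\varepsilon^{n-i})$. Therefore (2.1) gives
$$A\nabla^nW=-\varepsilon\partial_t\nabla^nW+\varepsilon\nabla^nN(W,W)=O_2(\varepsilon^{n+1}).$$
Applying (9.1) to $\partial_t^j\partial_x^\alpha\nabla^nW$, we conclude that $\nabla^{n+1}W=O_2(\varepsilon^{n+1})$. $\square$

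## References

[1] M. J. Lighthill, On sound generated aerodynamically. I, *Proc. R. Soc. A* **211** (1952).

[2] T. Kambe, T. Minota, Acoustic wave radiated by head-on collision of two vortex rings, *Proc. R. Soc. A* **386** (1983).

[3] W. L. Burke, Gravitational radiation damping of slowly moving systems calculated using matched asymptotic expansions, *J. Math. Phys.* **12** (1971).

[4] S. C. Crow, Aerodynamic sound emission as a singular perturbation problem, *Stud. Appl. Math.* **49** (1970).

[5] W. Möhring, On vortex sound at low Mach number, *J. Fluid Mech.* **85** (1978).

[6] V. I. Klyatskin, Sound radiation by a system of vortices, *Fluid Dyn.* **1** (1966).

[7] E. G. Broadbent, D. W. Moore, Acoustic destabilization of vortices, *Phil. Trans. R. Soc. A* **290** (1979).

[8] R. Ford, M. E. McIntyre, W. A. Norton, Balance and the slow quasimanifold: some explicit results, *J. Atmos. Sci.* **57** (2000).

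[9] S. Klainerman, A. Majda, Compressible and incompressible fluids, *Comm. Pure Appl. Math.* **35** (1982).

[10] S. Ukai, The incompressible limit and the initial layer of the compressible Euler equation, *J. Math. Kyoto Univ.* **26** (1986).

[11] S. Schochet, The mathematical theory of low Mach number flows, *ESAIM: M2AN* **39** (2005).

[12] B. Cheng, Improved accuracy of incompressible approximation of compressible Euler equations, arXiv:1402.0267.

[13] W. Layton, A. Novotný, On Lighthill's acoustic analogy for low Mach number flows, in *New Directions in Mathematical Fluid Mechanics*, Birkhäuser, 2010.

[14] M. Kunze, H. Spohn, Post-Coulombian dynamics at order 1.5, *J. Nonlinear Sci.* **11** (2001).

[15] T. C. Sideris, The lifespan of smooth solutions to the three-dimensional compressible Euler equations and the incompressible limit, *Indiana Univ. Math. J.* **40** (1991).

[16] S. Klainerman, T. C. Sideris, On almost global existence for nonrelativistic wave equations in 3D, *Comm. Pure Appl. Math.* **49** (1996).

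[17] F. G. Friedlander, Radiation fields and hyperbolic scattering theory, *Math. Proc. Cambridge Philos. Soc.* **88** (1980).

[18] P. J. Westervelt, Parametric acoustic array, *J. Acoust. Soc. Am.* **35** (1963).

[19] M. R. Ukhovskii, V. I. Yudovich, Axially symmetric flows of ideal and viscous fluids filling the whole space, *J. Appl. Math. Mech.* **32** (1968).

[20] A. Majda, *Compressible Fluid Flow and Systems of Conservation Laws in Several Space Variables*, Springer, 1984.

[21] R. S. Strichartz, Restrictions of Fourier transforms to quadratic surfaces and decay of solutions of wave equations, *Duke Math. J.* **44** (1977).
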